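# Billiards in every polygon have polynomial complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every polygon the number of generalized diagonals of length at most $T$ is bounded by a power of $T$. The exponent depends only on the number of sides. The same holds for families of periodic orbits, for bounce words, and for the combinatorial orders of footpoints. The best bound previously known for all polygons was Katok's subexponential bound of 1987. We also show that every polygon has at least $cT^2/\log^2T$ generalized diagonals of length at most $T$. Both bounds hold on every closed oriented flat surface with cone points.

## 1. Introduction

Bobok and Troubetzkoy [BT] asked whether a polygonal table is determined by the combinatorial record of one orbit, namely the cyclic order of its footpoints. Duchin, Erlandsson, Leininger and Sadanand [DELS] later showed that the set of all bounce sequences determines the table up to similarity, or up to an affine map if the table is right-angled. The underlying quantitative question is older and has remained open: how many different records can one table produce?

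Let $P$ be a simply connected polygon. Let $p_P(n)$ be the number of *bounce words* of length $n$, that is, sequences of $n$ sides hit consecutively by some orbit. Let $N_P(T)$ be the number of *generalized diagonals*, or orbits from a corner to a corner, of length at most $T$.

**Previous results.**

- For rational polygons, Masur [M1, M2] proved $N_P(T)\asymp T^2$. Cassaigne, Hubert and Troubetzkoy [CHT] deduced cubic bounds for $p_P$.
- For arbitrary polygons, Katok [K1] proved that the growth is subexponential; see also [GKT]. No explicit subexponential bound valid for all polygons was known (see the introduction of [Fu]).
- Scheglov [S1] proved $N_P(T)\le C\exp(T^\varepsilon)$ for almost every triangle.
- Polynomial bounds were known for a fixed initial direction [GT], for almost every fixed initial point [GR], and along a subsequence of lengths for Baire-generic polygons [KNT].
- The general lower bound was $p_P(n)\ge cn^2$ [T]. For almost every right triangle, Scheglov [S2] obtained $N_P(T)\ge cT^{2/\sqrt3-\varepsilon}$ along a subsequence.

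Polynomial growth has long been conjectured; see [Gu], in particular Problem 11 and the discussion before it. Katok [K2] conjectured the sharp form $N_P(T)=O(T^{2+\varepsilon})$.

**Theorem 1.** *There is an absolute constant $A$ with the following property. For every polygon $P$ with $k$ sides there are $c_P,C_P>0$ such that, for all large $T$ and $n$,*
$$
c_P\frac{T^2}{\log^2T}\le N_P(T)\le C_P\,T^{A\sqrt k},\qquad
c_P\frac{n^3}{\log^2 n}\le p_P(n)\le C_P\,n^{A\sqrt k}.
$$
*The upper bounds also hold for the number of families of parallel periodic orbits of length at most $T$, and for the number of combinatorial orders, in the sense of [BT], of $n$ consecutive footpoints.*

No genericity or Diophantine condition is imposed. Theorem 1 follows from a result on surfaces.

A *flat surface* $S$ is a closed connected oriented surface glued from finitely many Euclidean triangles by isometries of their sides. Let $\Sigma$ be its set of vertices; the cone angles are arbitrary. A *saddle connection* is a straight segment that meets $\Sigma$ exactly in its endpoints. Let $N_S(T)$ count those of length at most $T$. The holonomy group $\Gamma\subset SO(2)$ of $S\setminus\Sigma$ is finitely generated and abelian. Let $d$ be its rank.

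**Theorem 2.** *There is an absolute constant $A$ such that every flat surface satisfies, for all large $T$,*
$$
c_S\frac{T^2}{\log^2T}\le N_S(T)\le C_S\,T^{A\sqrt{d+1}}.
$$

This also covers surfaces of polyhedra and doubles of polygons with holes. By Masur's theorem, the lower bound is optimal up to the logarithm. We do not obtain Katok's exponent $2+\varepsilon$, nor an exponent independent of the number of sides.

**Idea of the upper bound.** We describe each itinerary of length $n$ with $O(\log n)$ bits. The lines realizing an itinerary form a convex cell. Cut the itinerary in two and describe the part with the smaller cell recursively. If the other cell is not thin, a packing argument identifies it with boundedly many further bits. This way of counting intersecting fat sets is standard in computational geometry.

A thin cell is pinched by two vertices that are close together along the orbit. We would like to restart the recursion from this short piece, but it does not determine the scale of the cell. We read the scale from the ordered list of directions of *all* the itineraries being counted. This is cheap, except at scales where the number of nearby directions jumps. The logarithms of these jumps telescope. So if there are $Z$ itineraries, the exceptional steps cost only $\varepsilon\log Z$ bits in total, and this term can be absorbed.

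**Conventions.** Logarithms are to base 2. The letter $C$ denotes absolute constants, and $c_S,C_S$ denote positive constants depending on $S$. They may change from line to line. We scale $S$ so that all edges have length at most 1.

## 2. Itineraries and words

An *itinerary of length $n$* is a sequence $e_0,\dots,e_n$ of edges, with their directions of crossing, that are crossed consecutively by a straight segment in $S\setminus\Sigma$. Let $q(n)$ be the number of these.

Consecutive crossings are at distance at most 1. Conversely, a segment of length $T$ crosses at most $C_S(T+1)$ edges. Indeed, a short segment far from $\Sigma$ crosses at most one edge. A short segment near a vertex subtends an angle less than $\pi$ there, so it crosses boundedly many.

An itinerary unfolds to a chain of $n$ triangles in the plane. An itinerary together with an orientation-preserving unfolding, taken up to translation, is a *corridor*. Each of its edges $e_i$ has a left and a right endpoint. An oriented line *realizes* the corridor if all left endpoints are strictly on its left and all right endpoints are strictly on its right. Such a line crosses each triangle from $e_i$ to $e_{i+1}$, and so gives a segment in $S\setminus\Sigma$ with this itinerary. The conditions are linear inequalities on the equation of the line.

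**Lemma 3.** *For $T\ge1$ and $n\ge0$,*
$$
N_S(T)\le C_S+\sum_{i\le C_ST}q(i),\qquad q(n+1)-q(n)\le 2N_S(n+2).
$$

*Proof.* These relations are standard (compare [CHT]). A saddle connection that is not an edge is determined by the edges it crosses. This gives the first inequality.

An itinerary of length $n$ has at most two extensions. If it has two, then by convexity some realizing line passes through the next vertex. The reversed itinerary is then the sequence of the first $n+1$ crossings for an open set of rays from that vertex. The saddle connections of length at most $n+2$ cut the circles of directions at the vertices into at most $2N_S(n+2)$ arcs. On each arc the first $n+1$ crossings are constant. ∎

We now recode corridors so that each letter advances by about one unit horizontally. This will make the exponent independent of the shapes of the triangles.

Consider corridors realized by a line of slope in $(-1,1)$, oriented to the right. Call left endpoints *upper vertices* and right endpoints *lower vertices*. Fix $m$ such that every segment crossing $m+1$ edges has length at least 200. A *block* is such a corridor with $m$ triangles. The horizontal displacement between the midpoints of its first and last edges is at least 100. Let $\tau(B)$ be this displacement for the block $B$, rounded up to an integer.

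A corridor with $mn$ triangles is a sequence of $n$ blocks. Replace each block $B$ by the *letters* $(B,1),\dots,(B,\tau(B))$. The resulting sequences and their factors are called *words*. The vertices of a letter are those of its block. A word determines, up to translation, the corridor formed by the blocks it meets.

Once a word is placed in the plane, its *cell* is the open convex set of affine functions whose graphs pass strictly below its upper vertices and strictly above its lower vertices. We identify affine functions with their graphs.

There is an integer $D=D(S)$, bounding all $\tau(B)$, for which the following hold.

**(P1)** If $U$ and $V$ are vertices of the letters at positions $i$ and $j$ of a word, then
$$|x_U-x_V-(i-j)|\le |i-j|/100+D.$$

**(P2)** An upper and a lower vertex of a word are at distance at least $1/D$.

**(P3)** Suppose two different words of the same length have the same letter at some position, and place them so that these letters coincide. Then their cells are disjoint.

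For (P1), rounding changes each displacement by at most $\tau(B)/100$, and blocks have bounded diameter. For (P2), property (P1) handles distant positions. Nearby positions lie in a corridor of bounded length. There are finitely many of these up to isometry, and in each a line separates the upper from the lower vertices. For (P3), a line through the common block determines a geodesic on $S$, and hence the preceding and following letters.

The main estimate is the following.

**Proposition 4.** *Let $\mathcal W$ be a set of words $w_0\cdots w_M$, with $M\ge2$, that together use at most $K$ different letters. Then for $0<\varepsilon\le1/2$,*
$$
|\mathcal W|^{1-\varepsilon}\le C_S\,K\,M^{C/\varepsilon}.
$$

## 3. The geometry of cells

Fix a word $w=w_0\cdots w_M$ placed in the plane, and a line $\ell$ in its cell with slope $\theta\in(-1,1)$. Put
$$L_1=1000D,\qquad L_0=200DL_1^2.$$
A *window* is an integer interval $I=[a,b]\subset[0,M]$ with $|I|:=b-a\ge L_1$. We write $w_I$ for the corresponding factor, and speak of the vertices and the cell of $I$. By (P1), the abscissae of the vertices of $I$ differ by at most $2|I|$.

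Let $x_I$ be the abscissa of any vertex of $I$. For an affine function $f$, put
$$\|f\|_I=|f'|+|f(x_I)|/|I|.$$
Then $|f(x_V)|\le2|I|\,\|f\|_I$ at every vertex $V$ of $I$. For windows $I'\subseteq I$, and any choice of base points,
$$
\|f\|_I\le3\|f\|_{I'},\qquad \|f\|_{I'}\le 3\frac{|I|}{|I'|}\,\|f\|_I. \tag{1}
$$

The lines of slope $t$ in the cell form an interval. When it is nonempty, its length in this norm is
$$
h_I(t)=\frac1{|I|}\min_{U,V}\bigl(y_U-y_V-t(x_U-x_V)\bigr),
$$
where $U$ ranges over the upper and $V$ over the lower vertices of $I$. The function $h_I$ is concave and 2-Lipschitz. If $h_I(t)>0$, we call the midpoint of the interval the *middle line* of slope $t$. The cell contains the open ball of radius $h_I(t)/4$ around it.

Let $J_I=\{t\in(-2,2):h_I(t)>0\}$. This open interval contains $\theta$ and depends only on the word $w_I$. Define three scales:
$$
\delta_I=|J_I|,\qquad \eta_I=\operatorname{dist}(\theta,\partial J_I),\qquad \omega_I=h_I(\theta).
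$$
*None of them decreases when $I$ is replaced by a subwindow.* Moreover,
$$
\omega_I\le2\eta_I\le\delta_I\le4. \tag{2}
$$
To see the first inequality, consider the endpoint of $J_I$ nearest to $\theta$. If it is a zero of $h_I$, use the Lipschitz bound. Otherwise it is $\pm2$, so $\eta_I\ge1$, while the two ends of an edge give $\omega_I\le2/|I|$.

Every line $\ell'$ of slope $t$ in the cell satisfies
$$
\|\ell'-\ell\|_I\le3|t-\theta|+\omega_I. \tag{3}
$$
Indeed, let $U,V$ attain the minimum in $h_I(\theta)$. Then $\ell'-\ell$ is at most $|I|\omega_I$ at $x_U$ and at least $-|I|\omega_I$ at $x_V$. Both abscissae are within $2|I|$ of $x_I$.

The next lemma cuts a window so that one of its parts is wide at the slope $\theta$.

**Lemma 5.** *Let $|I|\ge L_0$. We can cut $I$ at distance $\lfloor|I|/3\rfloor$ from one of its ends into two windows $H,H'$, sharing one position, such that*
$$\max(\omega_H,\omega_{H'})\ge\delta_I/10.$$

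*Proof.* Choose $\ell'$ in the cell whose slope differs from $\theta$ by at least $\delta_I/3$. Let $x_*$ be the abscissa at which it crosses $\ell$.

By (P1), the vertices of the first third of $I$ lie at least $|I|/5$ to the left of those of the last third. So one of these two thirds, say $H$, has all its vertices on one side of $x_*$, at horizontal distance at least $|I|/10$. At their abscissae, $\ell'-\ell$ has constant sign and absolute value at least $|I|\delta_I/30$.

Both lines are in the cell. Hence either all upper vertices of $H$ are at least this far above $\ell$, or all its lower vertices are at least this far below $\ell$. Thus $|H|\omega_H\ge|I|\delta_I/30$. ∎

Both parts have length between $|I|/4$ and $3|I|/4$.

A *dyadic subwindow* of $H=[a,b]$ is a window $G\subset H$ of length $2^j$ that either begins at a point $a+i2^{j-1}$, with $i$ an integer, or ends at $b$. There are at most $2|H|/2^j$ of this length. If $L_1\le2^j\le|H|$, any two positions of $H$ at distance at most $2^{j-1}$ lie in one of them.

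In the next lemma, $E$ measures how thin a cell is at scale $\delta$. Part (c) says that a thin cell is pinched in a short subwindow.

**Lemma 6.** *Let $|H|\ge L_0/4$ and $0<\delta\le\delta_H$. There is a number $E\ge1$ with these properties.*

*(a) For every $\sigma>0$, the cell of $H$ contains a ball of radius $\min(\sigma,\delta)/(32E)$ centered within $\sigma$ of $\ell$.*

*(b) $E\le\max(1,\delta/\omega_H)$.*

*(c) If $E>1024$, there is a dyadic subwindow $G\subset H$ such that $F=|H|/|G|$ satisfies*
$$F\ge2,\qquad E\le F^2,\qquad \eta_G\le F^2\delta.$$

*Proof.* Choose an open interval $J\subset J_H$ of length $\delta$ containing $\theta$. Put $h=\sup_J h_H$ and $E=\max(1,\delta/h)$. Since $h\ge\omega_H$, (b) holds.

Choose $t\in J$ with $h_H(t)\ge h/2$. The cell contains a ball of radius $h/8$ around the middle line of slope $t$. By (3), this line is within $3\delta+h$ of $\ell$. Contract the ball towards $\ell$ by the factor $\min(\sigma,\delta)/(3\delta+h)$. By convexity it stays in the cell. Since $h/(3\delta+h)\ge1/(4E)$, this proves (a).

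For (c), we have $h=\delta/E$. Let $U,V$ attain the minimum defining $h_H$ at the midpoint of $J$. Put
$$g(t)=y_U-y_V-t(x_U-x_V),\qquad \alpha=|x_U-x_V|.$$
The affine function $g$ is positive on $J$ and is at most $|H|\delta/E$ at the midpoint. Therefore
$$
\alpha\le2|H|/E,\qquad g(\theta)\le2|H|\delta/E. \tag{4}
$$

Let $2^j$ be the least power of two that is at least $\max(8\alpha,L_1)$, and put $F=|H|/2^j$. There are two cases:

- If $8\alpha\ge L_1$, then $F\ge|H|/(16\alpha)\ge E/32>32$.
- If $8\alpha<L_1$, then $F\ge|H|/(2L_1)\ge25DL_1$.

By (P1), the positions of $U$ and $V$ differ by at most $2(\alpha+D)\le2^{j-1}$. So both lie in a dyadic subwindow $G$ of length $2^j$. As $g$ is positive on $J_G$, we have $\alpha\eta_G\le g(\theta)$.

In the first case, $E\le32F\le F^2$. Also, by (4), $\eta_G\le2|H|\delta/(E\alpha)\le32F\delta/E\le F\delta$.

In the second case, (P2) gives $1/D\le|U-V|\le2\alpha+g(\theta)$. By (4) and $\delta\le4$, it follows that
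$$E\le12D|H|\le24DL_1F\le F^2.$$
Multiplying the same inequality by $D\eta_G$, and using $\eta_G\le2$, gives
$$\eta_G\le4Dg(\theta)\le8D|H|\delta\le16DL_1F\delta\le F^2\delta. \qquad ∎$$

## 4. Proof of Proposition 4

Let $Z=|\mathcal W|\ge1$. For each $w\in\mathcal W$, choose a line $\ell_w$ in its cell with slope $\theta_w\in(-1,1)$. Cells are open, so we may take these slopes pairwise distinct. Let $\Theta$ be the set of the $Z$ slopes.

We say that an object can be *specified with $b$ bits* from some data if a decoding rule recovers it from those data and a self-delimiting binary string of length at most $b$. The rule may depend on $S,\mathcal W,\Theta$ and $\varepsilon$, but not on $w$. The bound $b$ may depend on $w$. We use a prefix-free code in which a positive integer $i$ takes at most $2\log i+1$ bits.

Fix $w\in\mathcal W$, and use the notation of Section 3 with $\ell=\ell_w$ and $\theta=\theta_w$.

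### 4.1 Packing

**Lemma 7.** *Suppose we are given a window $H$, one letter of $w_H$ with its position and its placement in the plane, a line $\ell_0$, and $\sigma>0$. Suppose that, for some $R\ge1$, the cell of $H$ contains a ball of radius $\sigma/R$ centered within $300\sigma$ of $\ell_0$. Then $w_H$ can be specified with $C(1+\log R)$ bits.*

*Proof.* Take the base point of the norm at a vertex of the given letter. By (1), this changes distances by a factor of at most 3. Record the integer $R'=\lceil3R\rceil$.

Consider all words of the right length with the given letter at the given position. Keep those whose cell contains a ball of radius $\sigma/R'$ centered within $900\sigma$ of $\ell_0$. By (P3) these balls are disjoint, so comparing areas shows that at most $CR^2$ words remain. Record the index of $w_H$ in this list. ∎

### 4.2 The exceptional scales

For $s\in\mathbb Z$, put
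$$
\mu(s)=\#\{t\in\Theta:|t-\theta|\le2^s\},\qquad \lambda(s)=\log\frac{\mu(s+1)}{\mu(s-1)}.
$$
The function $\mu$ increases from 1 to $Z$, so $\sum_s\lambda(s)=2\log Z$. Hence the set
$$
\mathcal B=\bigcup_{s\in\mathbb Z}\,[\,s-5\varepsilon\lambda(s),\ s+5\varepsilon\lambda(s)\,]
$$
has Lebesgue measure at most $20\varepsilon\log Z$. Define
$$
\beta(r)=|\mathcal B\cap(\log r,\infty)|,\qquad \Psi(I)=\beta(\omega_I)+\beta(\delta_I).
$$
The function $\beta$ is nonincreasing, and is 1-Lipschitz as a function of $\log r$. In particular,
$$
0\le\Psi(I')\le\Psi(I)\le40\varepsilon\log Z\qquad\text{for } I'\subset I. \tag{5}
$$
Also put
$$s_I=\lfloor\log\eta_I\rfloor,\qquad b_I=\lfloor\log\mu(s_I-1)\rfloor.$$
The integer $b_I$ lies in $[0,\log Z]$ and does not decrease when $I$ is replaced by a subwindow.

Now let $|I|\ge L_0$. Cut $I$ into two parts $H,H'$ by Lemma 5, and put
$$\delta=\min(\delta_H,\delta_{H'}).$$
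Apply Lemma 6 to each part with this $\delta$. For the part $H$, write $E_H$ for the resulting number, and $G_H,F_H$ for the objects in (c) when they exist. Call $H$ *good* if
$$
E_H>1024\qquad\text{and}\qquad \lambda(s_{G_H})\le\varepsilon^{-1}\log F_H.
$$
The same definitions apply to $H'$, and the next two lemmas apply to either part.

**Lemma 8.** *If $H$ is not good, then $\log E_H\le\Psi(I)-\Psi(H')+10$.*

*Proof.* By (5), we may assume $E=E_H>1024$. Write $G=G_H$ and $F=F_H$. Then $\varepsilon\lambda(s_G)>\log F\ge1$. So $\mathcal B$ contains the interval of radius $4\log F$ around $\log\eta_G$.

By Lemma 6(b), the interval $Q=[\log\omega_H,\log\delta]$ has length at least $\log E$. By (2) and Lemma 6(c),
$$\omega_H/2\le\eta_H\le\eta_G\le F^2\delta.$$
Thus $\log\eta_G$ is within $2\log F$ of $Q$, and therefore
$$
\beta(\omega_H)-\beta(\delta)=|\mathcal B\cap Q|\ge\min(|Q|,2\log F)\ge\log E. \tag{6}
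$$

Since $\delta\le\delta_{H'}$,
$$
\Psi(I)-\Psi(H')\ge\beta(\omega_I)+\beta(\delta_I)-\beta(\omega_{H'})-\beta(\delta).
$$
Lemma 5 leaves two possibilities.

- If $\omega_H\ge\delta_I/10$, then $\beta(\delta_I)\ge\beta(\omega_H)-4$. We also have $\beta(\omega_I)\ge\beta(\omega_{H'})$.
- If $\omega_{H'}\ge\delta_I/10$, then $\beta(\delta_I)\ge\beta(\omega_{H'})-4$. We also have $\beta(\omega_I)\ge\beta(\omega_H)$.

In both cases $\Psi(I)-\Psi(H')\ge\beta(\omega_H)-\beta(\delta)-4$. Now apply (6). ∎

**Lemma 9.** *Let $H$ be good, and write $G=G_H$ and $F=F_H$. From $w_G$ and $b_G$, one can specify with $C\varepsilon^{-1}\log F$ bits a number $\sigma>0$ and a line $\ell_0$, placed relative to $w_G$, such that*
$$\sigma\le2F^2\delta,\qquad\|\ell_0-\ell\|_G\le7\sigma.$$

*Proof.* Write $s=s_G$, $b=b_G$ and $\eta=\eta_G$, so that $2^s\le\eta<2^{s+1}$. One bit specifies an endpoint $t_0$ of $J_G$ with $|t_0-\theta|=\eta$.

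Number the elements of $\Theta$ in increasing order, and mark those whose number is divisible by $2^b$. The elements within $2^{s-1}$ of $\theta$ have consecutive numbers, and there are at least $2^b$ of them. So one of them, $t$, is marked.

Both $t$ and $t_0$ are within $2^{s+1}$ of $\theta$. Since $H$ is good, the number of elements of $\Theta$ between them is at most
$$\mu(s+1)\le F^{1/\varepsilon}\mu(s-1)<F^{1/\varepsilon}2^{b+1}.$$
At most $2F^{1/\varepsilon}+1$ of these are marked. We can therefore specify $t$ with $C\varepsilon^{-1}\log F$ bits, by counting marked elements to the left or right of $t_0$.

Since $|t-\theta|\le\eta/2$, we have $t\in J_G$. Let $\ell_0$ be the middle line of slope $t$ for $G$, and let $\sigma=|t-t_0|$. Then $\eta/2\le\sigma\le3\eta/2\le2F^2\delta$. By (2) and (3), $\|\ell_0-\ell\|_G\le7\eta/2\le7\sigma$. ∎

### 4.3 One step of the encoding

**Lemma 10.** *If $|I|\ge L_0$, there is a window $I'\subset I$ with $|I'|\le3|I|/4$ that has the following properties. Write $\Delta=\log(|I|/|I'|)$.*

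*(i) From $I$, the window $I'$ can be specified with $C\Delta$ bits.*

*(ii) From $I$, $I'$, $w_{I'}$ and $b_{I'}$, the word $w_I$ can be specified with*
$$C\bigl(\varepsilon^{-1}\Delta+\Psi(I)-\Psi(I')\bigr)\ \text{ bits}.$$

*Proof.* Since $\Delta\ge\log(4/3)$, a bounded number of extra bits is harmless. We use them to record the cut, the names of the two parts, and which of the following cases occurs.

*Case 1: neither part is good.* Name the parts so that $\delta_{H'}=\delta$. Put $I'=H'$, $F=1$ and $\sigma=\delta$. Let $\ell_0$ be the middle line for $H'$ whose slope is the midpoint of $J_{H'}$. Both $\sigma$ and $\ell_0$ are determined by $w_{I'}$. By (2) and (3), $\|\ell_0-\ell\|_{I'}\le4\sigma$.

*Case 2: some part is good.* Let $H'$ be a good part, chosen with the larger value of $F$ if both are good. Put $I'=G_{H'}$ and $F=F_{H'}$. Specify $\sigma$ and $\ell_0$ by Lemma 9.

In both cases $\log F\le\Delta$. A dyadic subwindow of $H'$ is specified by $\lfloor\log F\rfloor$ and an index at most $2F$. This proves (i).

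In both cases we now have $\sigma\le2F^2\delta$ and $\|\ell_0-\ell\|_{I'}\le7\sigma$. By (1), the distance from $\ell_0$ to $\ell$ is at most $252\sigma$ in the norm of either part. By Lemma 6(a), the cell of each part contains a ball of radius $\sigma/(64F^2E)$ centered within $300\sigma$ of $\ell_0$, where $E$ is the number attached to that part.

In Case 1 we already know $w_{H'}$. In Case 2 we know a letter of it, and $E_{H'}\le F^2$. So Lemma 7 specifies $w_{H'}$ with $C(1+\log F)$ bits.

We now know the letter shared by $H$ and $H'$. Lemma 7 specifies $w_H$ with $C(1+\log F+\log E_H)$ bits. If $H$ is good, then $E_H\le F_H^2\le F^2$. Otherwise, Lemma 8 and (5) give
$$\log E_H\le\Psi(I)-\Psi(I')+10.$$
This proves (ii). ∎

### 4.4 Counting the descriptions

Starting from $I_0=[0,M]$, apply Lemma 10 repeatedly. We obtain $I_0\supset I_1\supset\dots\supset I_r$ with $|I_r|<L_0$ and $r\le C\log M$. If $M<L_0$, take $r=0$. The word $w$ is determined by four items.

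1. **The windows.** By Lemma 10(i), they take $C\log M$ bits in total.

2. **The word $w_{I_r}$.** There are at most $C_SK$ possibilities, because each letter has boundedly many possible successors.

3. **The integers $b_{I_1}\le\dots\le b_{I_r}$.** With $z=\lfloor\log Z\rfloor$, the number of possibilities is at most
$$\binom{z+r}{r}\le(1+\varepsilon)^{z+r}\varepsilon^{-r}\le Z^{2\varepsilon}M^{C/\varepsilon}.$$

4. **The strings of Lemma 10(ii)**, which recover $w_{I_{r-1}},\dots,w_{I_0}$ in turn. The bounds on their lengths telescope. By (5), the total is at most $C\varepsilon^{-1}\log M+C\varepsilon\log Z$.

Different words have different descriptions, so
$$Z\le C_S\,K\,M^{C/\varepsilon}Z^{C\varepsilon}.$$
Replacing $\varepsilon$ by $\varepsilon/C$ proves Proposition 4. ∎

## 5. The upper bound

Fix a reference placement of each triangle of $S$ by unfolding along a spanning tree of the dual graph. In any unfolding, crossing an edge multiplies the rotation relative to the reference placement by one of finitely many elements. These elements generate $\Gamma$. Let $\Gamma_n$ be the ball of radius $n$ for these generators, so that $|\Gamma_n|\asymp n^d$.

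Take each of the $q(mn)$ itineraries of length $mn$. For each $\gamma\in\Gamma_n$, unfold it with its first triangle rotated by $\gamma$ from the reference placement. This gives $q(mn)|\Gamma_n|$ different corridors. Choose a realizing line for each.

After one common rotation by a multiple of $2\pi/5$, at least a fifth of these lines point to the right and have slope in $(-1,1)$. The corresponding words have at most $Dn$ letters. Keeping those with the most frequent length, we get a set $\mathcal W$ with
$$|\mathcal W|\ge c_S\,q(mn)\,n^{d-1},\qquad M\le Dn.$$

A block is determined by its itinerary and the rotation of its first triangle. Apart from the common rotation, that rotation lies in $\Gamma_{(m+1)n}$. So we may take $K=C_Sn^d$.

Apply Proposition 4 with $\varepsilon=1/(2\sqrt{d+1})$. Since $1/(1-\varepsilon)\le1+2\varepsilon$, it gives
$$q(mn)\le C_S\,n^{1+2\varepsilon d+C/\varepsilon}.$$
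Every itinerary can be extended, so $q$ is nondecreasing. Hence, for $n\ge1$,
$$
q(n)\le C_S\,n^{C\sqrt{d+1}}. \tag{7}
$$
Together with Lemma 3, this proves the upper bound in Theorem 2.

## 6. The lower bound

Let $\mathcal U$ be the unit tangent bundle of $S\setminus\Sigma$, with normalized Liouville measure $\nu$. Let $X$ and $Y$ be the vector fields that parallel transport a unit vector $v$ in the directions $v$ and $v^\perp$. Their flows are defined almost everywhere and preserve $\nu$. Norms in this section are $L^2(\nu)$ norms.

The next lemma uses the Fourier decomposition of Guillemin and Kazhdan [GK]. This method was applied to flat cone surfaces by Forni and Moll [FM] and, to our knowledge, also underlies the recent proof of ergodicity for irrational triangles [OA].

**Lemma 11.** *Let $f$ be a real, compactly supported Lipschitz function on $\mathcal U$, and let $f_0$ be its average over the fibers. Then*
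$$\|\nabla f_0\|^2\le4\|Xf\|\,\|Yf\|.$$

*Proof.* By approximation we may take $f$ smooth. In a flat coordinate $z$, with $v=e^{i\varphi}$, put $\partial_+=e^{i\varphi}\partial_z$ and $\partial_-=e^{-i\varphi}\partial_{\bar z}$. These operators are globally defined, and
$$X=\partial_++\partial_-,\qquad -iY=\partial_+-\partial_-.$$
They commute, and $\partial_+^*=-\partial_-$. So the Fourier modes $f_j$ of $f$ in the fibers satisfy $\|\partial_+f_j\|^2=\|\partial_-f_j\|^2=:a_j$. Since $\partial_\pm$ shifts modes by $\pm1$,
$$\operatorname{Re}\,\langle(Xf)_j,(-iYf)_j\rangle=a_{j-1}-a_{j+1}.$$
Sum over odd $j\ge1$. As $a_j\to0$, the Cauchy–Schwarz inequality gives $a_0\le\|Xf\|\|Yf\|$. Finally, $a_0=\|\nabla f_0\|^2/4$. ∎

**Large empty ellipses are rare.** Let $T$ be large and put $\rho=\kappa(\log T)/T$, where $\kappa=\kappa(S)\ge1$ is chosen below. For $u=(z,v)\in\mathcal U$, let $R(u)$ be the supremum of the numbers $R$ for which the exponential map of $S\setminus\Sigma$ at $z$ is defined on the ellipse
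$$\{xv+yv^\perp:(x/T)^2+(y/\rho)^2<R^2\}.$$
Put $f=\min(1,\max(0,R(u)-1))$.

A slightly translated or rotated ellipse, shrunk by a proportional amount, is contained in the original one. So $f$ is Lipschitz. The triangle inequality for the elliptical norm gives $|Xf|\le1/T$ and $|Yf|\le1/\rho$. Also, $f$ vanishes within distance $\rho$ of $\Sigma$. By Lemma 11,
$$\|\nabla f_0\|^2\le4/(T\rho).$$

Fix a small annulus around one vertex. Integrate $\nabla f_0$ radially outward from the circle of radius $\rho$, where $f_0=0$, and apply Cauchy–Schwarz. This shows that the mean of $f_0$ on the annulus is at most $C_S\sqrt{\log(1/\rho)}\,\|\nabla f_0\|$. By the Poincaré inequality on $S$, the same bound holds for its mean on $S$. Hence
$$
\nu\{R\ge2\}\le\int f\,d\nu\le C_S\sqrt{\frac{\log(1/\rho)}{T\rho}}\le\frac{C_S}{\sqrt\kappa}\le\frac18
$$
for a suitable $\kappa$.

**Typical cells are small.** Move $u$ by the flow of $X$ for time $3T$ or $9T$, and then by the flow of $Y$ for time $\pm2\rho$. Call $u$ *typical* if its geodesic avoids $\Sigma$ and all four resulting vectors have $R<2$. The typical vectors have measure at least $1/2$.

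Given a large $n$, choose $T=c_Sn$ so that any $n+1$ consecutive crossings span a length of at least $12T$. Unfold the first $n+1$ crossings of a typical $u$, with its orbit along the positive $x$-axis starting at the origin.

Any other realizing line crosses the first and last edges in that order, so it is the graph of an affine function $g$. By convexity, the graphs of $tg$ for $0\le t\le1$ also realize the corridor. So the region they sweep over $T\le x\le11T$ maps locally isometrically into $S\setminus\Sigma$.

Suppose $|g|\ge4\rho$ throughout $[T,5T]$. Then this region contains the ellipse with semiaxes $2T$ and $2\rho$ centered at one of the points $(3T,\pm2\rho)$, which contradicts typicality. The same argument applies to $[7T,11T]$. So $|g|<4\rho$ somewhere in each of these two intervals, and therefore
$$|g'|\le4\rho/T,\qquad|g(0)|\le24\rho.$$

It follows that the vectors with the same first $n+1$ crossings as $u$ have measure at most $C_S\rho^2/T$. Such sets cover the typical vectors. Hence
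$$
q(n)\ge c_S\frac{T}{\rho^2}\ge c_S\frac{n^3}{\log^2n}. \tag{8}
$$
By Lemma 3, $q(n)\le q(0)+2nN_S(n+2)$. This gives the lower bound and completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 1

Triangulate $P$ by diagonals, and glue two copies along their boundaries to form a flat surface $S$. Billiard orbits lift to geodesics on $S$. Every holonomy rotation is a product of an even number of reflections in the directions of the $k$ sides, so $d\le k-1$. In what follows we enlarge $A$ by an absolute amount when necessary.

**Generalized diagonals.** Apart from the sides of $P$, saddle connections project to generalized diagonals, and each generalized diagonal has one or two lifts. The bounds on $N_P$ follow from Theorem 2.

**Bounce words.** Between two bounces, an orbit crosses each diagonal at most once. Thus $p_P(n)\le\sum_{i\le kn}q(i)$, and (7) gives the upper bound.

Conversely, the dual graph of the triangulation of $P$ is a tree. So a bounce word and a choice of the initial copy of $P$ determine all the intermediate crossings. Every itinerary of length $n$ occurs in the itinerary of a bounce word of length $n+3$, beginning at one of its first $k$ crossings. Hence $q(n)\le2k\,p_P(n+3)$, and (8) gives the lower bound.

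**Periodic orbits.** A family of parallel periodic orbits of length at most $T$ lifts to a maximal immersed cylinder of circumference at most $2T$. Its boundary contains a saddle connection of length at most $2T$. Each side of a saddle connection borders at most one such cylinder. So there are at most $2N_S(2T)$ families.

**Orders of footpoints.** Fix a bounce word of length $n$ and unfold it. The position of each footpoint on its side is a ratio of two linear forms in the homogeneous coordinates of the oriented line. The denominator has a fixed sign. The order of two footpoints on the same side is therefore the sign of a quadratic form.

An arrangement of $O(n^2)$ conics in the projective plane has $O(n^4)$ sign patterns. So there are at most $Cn^4p_P(n)$ combinatorial orders of $n$ consecutive footpoints. ∎

## References

[BT] J. Bobok, S. Troubetzkoy, *Does a billiard orbit determine its (polygonal) table?*, Fund. Math. 212 (2011); arXiv:0811.1094.

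[CHT] J. Cassaigne, P. Hubert, S. Troubetzkoy, *Complexity and growth for polygonal billiards*, Ann. Inst. Fourier 52 (2002).

[DELS] M. Duchin, V. Erlandsson, C. Leininger, C. Sadanand, *You can hear the shape of a billiard table: symbolic dynamics and rigidity for flat surfaces*, Comment. Math. Helv. 96 (2021).

[FM] G. Forni, N. Moll, *Cohomological equation for geodesic flows on flat surfaces*, preprint.

[Fu] K. Fu, *Siegel–Veech measures of convex flat cone spheres*, arXiv:2504.14731.

[GK] V. Guillemin, D. Kazhdan, *Some inverse spectral results for negatively curved 2-manifolds*, Topology 19 (1980).

[GKT] G. Galperin, T. Krüger, S. Troubetzkoy, *Local instability of orbits in polygonal and polyhedral billiards*, Comm. Math. Phys. 169 (1995).

[GR] E. Gutkin, M. Rams, *Growth rates for geometric complexities and counting functions in polygonal billiards*, Ergodic Theory Dynam. Systems 29 (2009).

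[GT] E. Gutkin, S. Troubetzkoy, *Directional flows and strong recurrence for polygonal billiards*, Pitman Res. Notes Math. 362 (1996).

[Gu] E. Gutkin, *Billiard dynamics: an updated survey with the emphasis on open problems*, Chaos 22 (2012); arXiv:1301.2547.

[K1] A. Katok, *The growth rate for the number of singular and periodic orbits for a polygonal billiard*, Comm. Math. Phys. 111 (1987), 151–160.

[K2] A. Katok, *Five most resistant problems in dynamics*, lecture, 2004.

[KNT] T. Krüger, A. Nogueira, S. Troubetzkoy, *On the complexity of polygonal billiards*, arXiv:2312.04133.

[M1] H. Masur, *Lower bounds for the number of saddle connections and closed trajectories of a quadratic differential*, in Holomorphic Functions and Moduli I, Springer, 1988.

[M2] H. Masur, *The growth rate of trajectories of a quadratic differential*, Ergodic Theory Dynam. Systems 10 (1990).

[OA] OpenAI, *Ergodicity of triangular billiards with an irrational angle*, preprint, 2026.

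[S1] D. Scheglov, *Complexity growth of a typical triangular billiard is weakly exponential*, arXiv:1208.4679.

[S2] D. Scheglov, *Complexity lower bound for typical right triangular billiards*, arXiv:2207.00910.

[T] S. Troubetzkoy, *Complexity lower bounds for polygonal billiards*, Chaos 8 (1998).
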